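\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\oH}{\overline{H}_1}
\newcommand{\HM}{\check{HM}}
\newcommand{\op}{\operatorname}
\newcommand{\step}[1]{\vskip.1in\noindent{\em #1}}

\begin{document}

\title[HF=ECH and cobordism maps]{The equivalence of Heegaard Floer homology and embedded contact homology: cobordism maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
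We show that, with $\Z/2\Z$ coefficients, the isomorphism of $HF^+$ with embedded contact homology, or equivalently with monopole Floer homology, can be chosen to commute with cobordism maps. For rational homology spheres, one choice works for all cobordisms with $b_1=0$. For arbitrary $3$-manifolds we treat one cobordism at a time, under a condition on first homology. We deduce that the Ozsv\'ath--Szab\'o invariant of every closed $4$-manifold with $b^+\geq 2$ equals its Seiberg--Witten invariant modulo $2$. The proof uses Whitehead doubles to turn cobordism maps into actions of first homology, which the known isomorphism respects.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed oriented $3$-manifold. All Floer homology groups in this paper have coefficients in $\F=\Z/2\Z$. Colin, Ghiggini and Honda \cite{CGH} constructed a quasi-isomorphism $\Phi^+:CF^+(-M)\to ECC(M)$ that commutes with the $U$-maps up to homotopy. Taubes \cite{Ta} identified $ECH(M)$ with the monopole Floer homology $\HM(-M)$. Kutluhan, Lee and Taubes \cite{KLT} identified $HF^+$ with $\HM$ as modules over
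$$\A(M)=\F[U]\otimes\Lambda^*\oH(M),\qquad \oH=H_1(\,\cdot\,;\Z)/\op{Tors}.$$

These comparisons with $HF^+$ concern one $3$-manifold at a time. Compatibility with cobordism maps has remained open; see \cite{Be,Ii} for recent statements of the problem. So has the conjecture of Ozsv\'ath and Szab\'o \cite{OS2} that their $4$-manifold invariant is the Seiberg--Witten invariant, which had been checked in special cases, for instance in \cite{OS5,JM}. Our first result is the following:

\begin{thm}\label{thm: natural}
There are isomorphisms of $\F[U]$-modules
$$\Psi_{Y,\fs}:HF^+(Y,\fs)\stackrel\sim\to \HM(Y,\fs),$$
one for each $\op{Spin}^c$ rational homology sphere $(Y,\fs)$, such that the diagram
\begin{equation}\label{eqn: square}
\begin{CD}
HF^+(Y_0,\fs_0) @>{HF^+(W,\ft)}>> HF^+(Y_1,\fs_1)\\
@V{\Psi}VV @VV{\Psi}V\\
\HM(Y_0,\fs_0) @>{\HM(W,\ft)}>> \HM(Y_1,\fs_1)
\end{CD}
\end{equation}
commutes for every $\op{Spin}^c$ cobordism $(W,\ft)$ between such manifolds with $b_1(W)=0$.
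\end{thm}

In particular $\Psi$ commutes with diffeomorphisms. Composing with Taubes's isomorphism gives isomorphisms $HF^+(-M)\simeq ECH(M)$ that commute with $U$ and with the maps that \cite{HT} assigns to connected exact symplectic cobordisms with $b_1=0$ between rational homology spheres.

For general $3$-manifolds, call a cobordism $W$ from $Y_0$ to $Y_1$ {\em tight} if $\oH(Y_0)\to\oH(W)$ is surjective and $\oH(Y_1)\to\oH(W)$ is bijective.

\begin{thm}\label{thm: tight}
If $(W,\ft)$ is a tight $\op{Spin}^c$ cobordism, then there are isomorphisms of $\A(Y_0)$- and $\A(Y_1)$-modules that make Diagram~\eqref{eqn: square} commute.
\end{thm}

The case $W=[0,1]\times M$ is the isomorphism of \cite{CGH,KLT}, which we use as an input. Theorem~\ref{thm: tight} is enough to prove the conjecture of Ozsv\'ath and Szab\'o modulo $2$, with no condition on homology:

\begin{thm}\label{thm: closed}
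Let $\mathcal X$ be a closed connected oriented smooth $4$-manifold with $b^+\geq 2$. For every $\op{Spin}^c$ structure $\ft$, the mod $2$ Ozsv\'ath--Szab\'o and Seiberg--Witten invariants of $(\mathcal X,\ft)$ are the same function $\A(\mathcal X)\to\F$.
\end{thm}

\begin{rmk}
We do not prove the strongest expected statement, namely that one family of isomorphisms commutes with all cobordisms between all $3$-manifolds, and we do not treat signs. The isomorphisms $\Psi$ come from a compactness argument. We do not claim that they agree with $\Phi^+$, or that they preserve gradings or contact classes.
\end{rmk}

\subsection*{Sketch of proof}

\step{Step 1.} For a framed link $C\subset Y$, let $Y_C$ be $0$-surgery on its Whitehead double. The kernel of the cobordism map $i_C$ from $Y$ to $Y_C$ can be read from the action of $H_1(Y_C)$. Hence the two theories have isomorphic configurations of such kernels (Section~\ref{section: whitehead}).

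\step{Step 2.} For a large class of cobordisms made of $2$-handles, the kernel of the cobordism map is approximated by kernels of maps $i_C$. Hence one isomorphism preserves all these kernels (Section~\ref{section: kernels}).

\step{Step 3.} The Floer homology of a surgery on $Z$ is exhausted by subquotients of the Floer homology of the manifolds $Z_C$. Step 2 therefore induces compatible isomorphisms for these surgeries, and Theorem~\ref{thm: tight} follows (Section~\ref{section: Psi}).

\step{Step 4.} Using Kirby calculus, we remove the dependence on the surgery presentation (Section~\ref{section: natural}).

\step{Step 5.} We cut a closed $4$-manifold along the boundary of a neighborhood of a surface of square zero and apply Theorem~\ref{thm: tight} (Section~\ref{section: closed}).

\vskip.1in
The Whitehead doubles play the role of Casson's kinky handles. Eli, Hom and Lidman \cite{EHL} also use the $H_1$-action when computing cobordism maps involving Whitehead doubles. The doubling argument in Lemma~\ref{lemma: ribbon} is due to Zemke \cite{Z5} and to Daemi, Lidman, Vela-Vick and Wong \cite{DLVW}. The handle slides in Lemma~\ref{lemma: kirby} go back to Wall \cite{Wa} and to Fenn and Rourke \cite{FR}.

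\section{The two Floer theories}\label{section: input}

This section lists the known results that we use and draws some formal consequences. Manifolds are smooth, connected and oriented, and cobordisms have two nonempty connected ends. Cobordisms are composed from right to left, and a $\op{Spin}^c$ structure is omitted from the notation once it is fixed. A knot is {\em torsion} if its homology class is.

\subsection{Common properties}

We write $\sF=HF^+$ and $\sG=\HM$, and $\sH$ stands for either. Put $\sH(Y)[N]=\ker U^N$. For (P1)--(P5) see \cite{OS1,OS2,JTZ,Z1,Z3} in the case of $\sF$, and \cite{KM,KMOS} in the case of $\sG$.

\begin{itemize}
\item[(P1)] $\sH(Y)=\bigoplus_\fs\sH(Y,\fs)$ is an $\A(Y)$-module, and is the union of the finite submodules $\sH(Y)[N]$. If $\fs$ is not torsion, $\sH(Y,\fs)$ is finite. If $\fs$ is torsion, it is $\Q$-graded and finite in each degree.

\item[(P2)] A $\op{Spin}^c$ cobordism induces a $U$-equivariant map $\sH(W,\ft)$. It depends only on the diffeomorphism type relative to the boundary, and is the identity for a product. It intertwines classes in $H_1$ of the two ends that agree in $\oH(W)$. If both ends are torsion, it has degree $\frac14(c_1(\ft)^2-2\chi(W)-3\op{sign}(W))$. Each element is killed by all but finitely many $\sH(W,\ft)$, so the {\em total map} $\sum_\ft\sH(W,\ft)$ is defined. Finally,
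$$\sH(W_2,\ft_2)\sH(W_1,\ft_1)=\sum_{\ft|_{W_1}=\ft_1,\ \ft|_{W_2}=\ft_2}\sH(W_2W_1,\ft).$$

\item[(P3)] Blowing up $(W,\ft)$, with $c_1=2k+1$ on the exceptional sphere, multiplies the map by $U^{k(k+1)/2}$.

\item[(P4)] Let $K\subset B$ be a knot and let $X^\lambda$ be surgery with framing $\lambda$. The total maps of the $2$-handle cobordisms form an exact triangle
$$\sH(B)\stackrel{d^\lambda}\longrightarrow\sH(X^\lambda)\stackrel{e^\lambda}\longrightarrow\sH(X^{\lambda+1})\stackrel{f^{\lambda+1}}\longrightarrow\sH(B).$$

\item[(P5)] If $W$ contains a closed surface $\Sigma$ of genus $g$ with $\Sigma^2\geq0$ and $|\langle c_1(\ft),\Sigma\rangle|+\Sigma^2>\max(0,2g-2)$, then $\sH(W,\ft)=0$.

\item[(P6)] The map $\sH(Y)\to\sH(Y\#S^1\times S^2)$ of a $2$-handle on a $0$-framed unknot is the $1$-handle map followed by the action of the circle $\gamma=S^1\times\{pt\}$.

\item[(P7)] $\sF(Y,\fs)\simeq\sG(Y,\fs)$ as $\A(Y)$-modules. If $\fs$ is torsion, the isomorphism preserves the $\Q$-grading.
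\end{itemize}

For $\sF$, (P6) is the computation in a genus one Heegaard diagram. For $\sG$, it is the connected sum formula of \cite[Part V, \S6]{KLT} applied to the relative invariants of $S^1\times B^3$ and $D^2\times S^2$, the second of which is $\gamma$ times the first.

Property (P7), with relative gradings, is the main theorem of \cite{KLT}, taken with $\F$ coefficients; see \cite[\S31.1]{KM} for the passage from balanced to exact perturbations. The absolute gradings agree by \cite{Ra,CG,HR}. Here we normalize the grading of $\sG$ so that (P2) holds.

The sum in (P2) has one term if $H^1(W_1)\oplus H^1(W_2)$ surjects onto $H^1$ of the middle manifold. This holds when $W_1$ is tight, and we use that without comment.

We use the letters $d,e,f$ for the cobordisms in (P4) as well as for their total maps, and write $d_\ft,e_\ft,f_\ft$ for the components. The cobordism $e^\lambda d^\lambda$ is a blow-up of $d^{\lambda+1}$, and $f^{\lambda+1}e^\lambda$ is a blow-up of $f^\lambda$. If $K$ is torsion, we identify a framing with its rational self-linking number. If $K$ is null-homologous, we index the components of $d$ and $f$ by the value $c$ of $c_1$ on a capped Seifert surface.

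\subsection{Formal consequences}

\begin{lemma}\label{lemma: formal} $\mbox{}$
\begin{enumerate}
\item The $1$-handle maps identify $\sH(Y\#m(S^1\times S^2))$ with $\sH(Y)\otimes\Lambda^*(\gamma_1,\dots,\gamma_m)$. The $3$-handle maps send $z\otimes\gamma_1\cdots\gamma_m$ to $z$.
\item Let $V$ be the trace of a framed knot $K\subset Y$ and let $\overline V$ be its reverse. Then $\sum_\ft\sH(\overline V,\ft)\sH(V,\ft)$ is the action of $[K]$.
\item If $S\subset W$ is a sphere with $S^2=\langle c_1(\ft),S\rangle=0$, then $\sH(W,\ft)=\sH(W,\ft+PD[S])$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The total map of a blow-up is zero by (P3). So (P4) for an unknot gives a short exact sequence $0\to\sH(Y)\to\sH(Y\#S^1\times S^2)\to\sH(Y)\to0$. By handle cancellation, the $1$-handle is a right inverse of the surjection and the $3$-handle is a left inverse of the injection. Now apply (P6) and induct.

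(2) The cobordism $\overline VV$ is the trace of $K$ and a $0$-framed meridian. By (P5), only $\op{Spin}^c$ structures with $c_1=0$ on the doubled cocore contribute, so the sum is the total map of $\overline VV$. Attach the meridian first and apply (P6). The handle on $K$ then cancels the $1$-handle and makes $\gamma$ homologous to $\pm K$.

(3) Blow up a point of $S$, with $c_1=-1$ on the exceptional sphere $E$. Then $S-E$ is a $(-1)$-sphere on which $c_1=1$. By (P3), adding $PD[S-E]$ does not change the map. The new $\op{Spin}^c$ structure has $c_1=1$ on $E$ and blows down to $\ft+PD[S]$.
\end{proof}

\begin{lemma}\label{lemma: image}
Let $K\subset B$ be null-homologous and let $D^\lambda=\sum_\ft\op{im}d^\lambda_\ft$. If $y\in\sH(X^0)$ satisfies $e^{n}\cdots e^1e^0y=0$ for some $n$, then $y\in D^0$.
\end{lemma}

\begin{proof}
For $w\in\sH(B,\fs)$, (P3) gives
$$e^\lambda d^\lambda_cw=\sum_{k\geq0}U^{k(k+1)/2}\big(d^{\lambda+1}_{c+2k+1}w+d^{\lambda+1}_{c-2k-1}w\big).$$
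We show that $d_c^{\lambda+1}w\in e^\lambda D^\lambda$, by induction on the least $N$ with $U^Nw=0$. By the formula and the inductive hypothesis, the class of $d^{\lambda+1}_cw$ modulo $e^\lambda D^\lambda$ is independent of $c$. It vanishes for large $c$. Thus $D^{\lambda+1}\subset e^\lambda D^\lambda$. Since $\ker e^\lambda\subset D^\lambda$ by (P4), the condition $e^\lambda y'\in D^{\lambda+1}$ implies $y'\in D^\lambda$. Apply this for $\lambda=n,\dots,0$.
\end{proof}

\section{Whitehead doubles}\label{section: whitehead}

In this section we define the maps $i_C$, compare their kernels in the two theories, and carry out two computations in knot Floer homology.

\subsection{The maps $i_C$, $p_C$ and $\sigma_C$}

Let $C\subset Y$ be a framed knot. Let $J$ be its Whitehead double, untwisted with respect to the framing. We choose the clasp so that $J$ is obtained from an unknot by $(-1)$-surgery on a circle $\kappa$ around a crossing of the clasp. Let $Y_C$ be $0$-surgery on $J$ and let $\gamma$ be the meridian of $J$. Then $H_1(Y_C)=H_1(Y)\oplus\Z\gamma$.

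The genus one Seifert surface of $J$ closes up to a torus. By (P5) only $\op{Spin}^c$ structures with $c_1=0$ on this torus matter, and we identify these with $\op{Spin}^c$ structures on $Y$. Likewise, a cobordism $(W,\ft)$ that is a product near $C$ gives a cobordism $(W_C,\ft)$.

There are three cobordisms supported near $C$. We use the same letters for their maps.
\begin{itemize}
\item $i_C:Y\to Y_C$ is the $2$-handle on $J$.
\item $p_C:Y_C\to Y$ is its reverse, a $2$-handle on $\gamma$.
\item $\sigma_C:Y\to Y\#S^1\times S^2\to Y_C$ is a $1$-handle followed by a $(-1)$-framed $2$-handle on $\kappa$, with $c_1=1$.
\end{itemize}
For a link $C$ we do this to every component, compose the maps, and let $\omega_C$ be the product of the meridians $\gamma$.

\begin{lemma}\label{lemma: identities}
The three maps are $\A(Y)$-linear and commute with the maps of cobordisms that are products near $C$. They satisfy
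$$p_C\sigma_C=\op{id},\qquad i_Cp_C=\omega_C,\qquad i_C=\omega_C\sigma_C.$$
If $C$ is a $0$-framed unlink, then $i_C$ is injective, and its image is the set of elements killed by all the $\gamma$.
\end{lemma}

\begin{proof}
Assume that $C$ is a knot. Handles attached in disjoint regions commute. Each sum in (P2) has one term, because $H^1(Y)$ extends over the three cobordisms and the remaining generator of $H^1(Y_C)$ extends over $W_C$.

In $p_C\sigma_C$ the handle on $\gamma$ cancels the $1$-handle, leaving a blow-up of the product. The second identity is Lemma~\ref{lemma: formal}(2), and the third follows from the first two. The last sentence follows from (P6) and Lemma~\ref{lemma: formal}(1).
\end{proof}

\begin{prop}\label{prop: KS}
Let $C_1,\dots,C_n\subset Y$ be disjoint framed links. There is an $\A(Y)$-module isomorphism $\sF(Y,\fs)\to\sG(Y,\fs)$ that maps $\ker i_{C_j}$ onto $\ker i_{C_j}$ for all $j$. It preserves the grading if $\fs$ is torsion.
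\end{prop}

\begin{proof}
Let $\mathcal K_n$ be the category of $U$-torsion $\A(Y)$-modules with finite $\ker U$ and with $n$ distinguished submodules, all graded if $\fs$ is torsion. Its endomorphism rings are finitely generated modules over $\F[[U]]$, or finite in the graded case. So $\mathcal K_n$ is a Krull--Schmidt category, and direct summands can be cancelled.

We induct on $n$, for all $Y$ at once. The case $n=0$ is (P7). Put $C=C_n$, and give $\sH(Y_C)$ the submodules $\ker i_{C_1},\dots,\ker i_{C_{n-1}}$ and $\ker\omega_C$. By the inductive hypothesis for $Y_C$, the two resulting objects of $\mathcal K_n$ are isomorphic, since an $\A(Y_C)$-module isomorphism preserves $\ker\omega_C$.

By Lemma~\ref{lemma: identities},
$$\sH(Y_C)=\sigma_C\sH(Y)\oplus\ker p_C\quad\text{in }\mathcal K_n.$$
Up to a fixed shift in grading, the first summand is the object that we want to compare. In the second summand the $n$th submodule is everything. By the inductive hypothesis for $Y$, the first summands are isomorphic in $\mathcal K_{n-1}$. By cancellation, the second summands are isomorphic in $\mathcal K_{n-1}$, and therefore in $\mathcal K_n$. Cancelling them in $\mathcal K_n$ proves the proposition.
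\end{proof}

\subsection{Large surgeries}

Let $K\subset B$ be a torsion knot. Its knot Floer complex $CFK(K)$ is free over $R=\F[u,v]$, where $U=uv$. Consider the exact sequence of $R$-modules
\begin{equation}\label{eqn: E}
0\to\frac{R[U^{-1}]}{R}\to\frac{R[U^{-1}]}{R[u^{-1}]}\oplus\frac{R[U^{-1}]}{R[v^{-1}]}\to\mathcal E\to0.
\end{equation}
The module $\mathcal E$ has basis $u^{-a}v^{-b}$ with $a,b\geq1$. Tensored with $CFK(K)$, the first term is the usual complex $A^+$, and the first map is the usual pair of projections to $CF^+(B)$. These complexes split according to $\op{Spin}^c$ structure and Alexander grading. We use the following facts.

\begin{itemize}
\item[(K1)] (\cite[\S4]{OS3}, \cite[\S4]{OS4}.) For $\lambda\gg0$, each $\sF(X^\lambda,\fs)$ is the homology of a summand of $A^+$, and the two projections are two components of $f^\lambda$. In all but finitely many summands, one projection is a quasi-isomorphism. Thus, for each $\op{Spin}^c$ structure on $B$, some $f^\lambda_\ft$ extending it is an isomorphism when $\lambda\gg0$. Dually, so is some $d^\lambda_\ft$ when $\lambda\ll0$.

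If $K$ is null-homologous, $k\geq0$ is fixed and $n\gg0$, then the target of $d_c^{-n}$ with $|c|=n-2k$ is the homology of the summand of $CFK(K)\otimes\mathcal E$ in Alexander grading $\pm k$.

\item[(K2)] Suppose that a knot $T$ is obtained from the unknot in $S^3$ by attaching $1$- and $2$-handles in its complement, and let $\theta\in CFK(T)$ be the image of the generator. Then $CFK(K\#T)\simeq CFK(K)\otimes CFK(T)$, and under (K1) the map from a large surgery on $K$ to the corresponding surgery on $K\#T$ is induced by $\op{id}\otimes\theta$.
\end{itemize}
Fact (K2) is an instance of the functoriality of knot Floer homology \cite{Z2}. The isomorphisms of (K1) are the maps of $2$-handles attached in the complement of an unknot, and the K\"unneth isomorphism is also a link cobordism map \cite[\S5]{Z4}. Both therefore commute with the given handles.

When $C$ consists of $m$ meridians of $K$ with framing $0$, we write the subscript $m$ in place of $C$. Then $B_m=B\#m(S^1\times S^2)$, and $X^\lambda_m$ is surgery on the connected sum of $K$ with $m$ copies of a genus one knot $T_1\subset S^1\times S^2$. This $T_1$ is the knotification of a Hopf link.

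\begin{lemma}\label{lemma: large}
Fix $N\geq1$.
\begin{enumerate}
\item For each torsion knot $K$ there is an $m$ with the following property for all $\lambda\gg0$: if $z\in\sF(X^\lambda)[N]$ and $f^\lambda_\ft z=0$ for all $\ft$, then $i_mz=0$.
\item Let $K$ be an unknot, $\ell\geq1$ and $m\geq2N+\ell/2$. Then $i_md^{-\ell}$ vanishes on $\sH(B)[N]$, in both theories.
\item Let $\ell,m$ be as in (2), and let $K$ be a sum of $m$ left-handed trefoils in a ball of $B$. Then $d^{-\ell}$ vanishes on $\sF(B)[N]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a model of $CFK(T_1)$ whose differential vanishes modulo $(u,v)$. Its generators lie on one diagonal $\op{gr}_w+\op{gr}_z=\pm1$ \cite[\S9]{OS3}, and $u$ and $v$ each lower this sum by $2$. The cobordism $\sigma_1$ produces an element in bigrading $(\frac12,\frac12)$, which is nonzero because $p_1\sigma_1=\op{id}$. So the diagonal is $+1$. The element $\theta$ produced by $i_1$ has bigrading $(-\frac12,-\frac12)$, and hence lies in $(u,v)CFK(T_1)$. By (K2), $i_m$ is given by tensoring with an element $\theta^{\otimes m}$ divisible by the ideal $(u,v)^m$.

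(1) Consider the homology classes of $A^+$ that are killed by $U^N$ and by both projections. By (K1) there are finitely many. By \eqref{eqn: E}, each is the image of a cycle of $CFK(K)\otimes\mathcal E$ under the connecting map. Every element of $\mathcal E$ is killed by a power of $(u,v)$. So tensoring with $\theta^{\otimes m}$ kills all these cycles for $m$ large. Now apply (K1) and (K2).

(2) By (P3), for $n\gg0$ each $d_c^{-\ell}$ factors through some $d^{-n}_{c'}$ with $|c'|=n-2k$ and $0\leq k\leq\ell/2$. The other factor is a composite of components of the maps $e$, which commute with $i_m$. So it suffices to show that $i_m$ kills the $U^N$-torsion in the target of $d^{-n}_{c'}$.

For $\sF$, the map $U$ is surjective on $\mathcal E$, so such a class is represented by a cycle whose coefficients in $\mathcal E$ are killed by $U^N$. These coefficients are sums of monomials $u^{-a}v^{-b}$ with $\min(a,b)\leq N$ and $|a-b|=k$. They are killed by $(u,v)^{2N+k}$, and hence by $\theta^{\otimes m}$. The assertion for $\sG$ follows from that for $\sF$ by Proposition~\ref{prop: KS}.

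(3) The left-handed trefoil is obtained from the unknot by $(-1)$-surgery on a crossing circle. The resulting $\theta$ has bigrading $(0,0)$, while the generators of the trefoil complex lie on the diagonal $\op{gr}_w+\op{gr}_z=2$. So $\theta$ is divisible by $(u,v)$, and the proof of (2) applies with $m$ of these handles in place of $i_m$. On $\sF(B)$ the handles induce the identity, by (P3).
\end{proof}

\subsection{A ribbon cobordism}

The next lemma will separate the $\op{Spin}^c$ structures on a $2$-handle.

\begin{lemma}\label{lemma: ribbon}
Let $K\subset X$ be a framed torsion knot and let $P$ be a sufficiently large odd integer. There is a tight cobordism $r:X\to X'$, supported near $K$, with the following properties:
\begin{enumerate}
\item $r$ consists of a $1$-handle and a $2$-handle that runs algebraically $P$ times over it, and the trace of $K$ is $r$ followed by one $2$-handle;
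\item $\sH(r,\rho)$ is an isomorphism for every $\op{Spin}^c$ structure $\rho$, in both theories.
\end{enumerate}
\end{lemma}

\begin{proof}
Lower the framing of $K$ by $P$, do surgery, and let $K'\subset B$ be the dual knot. For $P$ large, $K'$ is torsion and $X$ is the surgery $X^{\lambda_0}$ on $K'$ with a framing $\lambda_0>0$.

Let $T\subset\Lambda$ be obtained from the unknot in $S^3$ by surgery on two meridians with framings $P$ and $-P$. It is the connected sum of the cores of Heegaard solid tori in $L(P,1)$ and $-L(P,1)$. Slide the second meridian over the first. It becomes a $0$-framed unknot that is split from $T$ and links the first meridian $P$ times. Regard it as a dotted circle. Then $(\Lambda,T)$ is obtained from the unknot by a $1$-handle and a $2$-handle.

Summing with $K'$ gives cobordisms $r^\lambda$ from $X^\lambda$ to the $\lambda$-surgery on $K'\#T$, and $r^\infty$ from $B$ to $B\#\Lambda$. Put $r=r^{\lambda_0}$. In $X$ the first meridian is $K$ with its original framing. Cancelling the $1$-handle therefore gives the trace of $K$, which proves (1). For $\lambda\geq\lambda_0$, including $\lambda=\infty$, this meridian is torsion, so $r^\lambda$ is tight.

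Each $\op{Spin}^c$ structure on $X^\lambda$ has $P$ extensions $\rho$ over $r^\lambda$. The attaching circle of the $2$-handle acts as the circle of the $1$-handle, since $P$ is odd. So parts (1) and (2) of Lemma~\ref{lemma: formal} give
$$\sum_\rho\sH(\overline{r^\lambda},\rho)\sH(r^\lambda,\rho)=\op{id}.$$
The $P$ terms are equal, by Lemma~\ref{lemma: formal}(3) applied to the doubled cocore. Hence each term is the identity, and $\sH(r^\lambda,\rho)$ is injective.

The modules involved are Artinian, so an injection between isomorphic ones is bijective. By (P7), it therefore remains to prove that $\sF(r,\rho)$ is surjective.

Let $Q^\lambda=\bigoplus_\rho\ker\sF(\overline{r^\lambda},\rho)$, which is a complement to the images of the maps $\sF(r^\lambda,\rho)$. The handles of $r$ are disjoint from those in the triangle (P4) for $K'\#T$. So a $\op{Spin}^c$ structure on a cobordism of that triangle extends over $r$ at one end if and only if it does at the other, and its map then commutes with those of $r$ and $\overline r$. Thus $Q^\infty,Q^\lambda,Q^{\lambda+1}$ form an exact triangle for $\lambda\geq\lambda_0$.

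Since $\Lambda$ is an $L$-space, the K\"unneth formula and injectivity give $Q^\infty=0$. In each $\op{Spin}^c$ structure $CFK(T)\simeq R$, so the element $\theta$ of (K2) is a monomial. Setting $u=1$ or $v=1$ recovers the map from $S^3$ to $\Lambda$, which is an isomorphism for the same reason. Hence $\theta=1$, and $Q^\lambda=0$ for $\lambda\gg0$ by (K2). The triangles now give $Q^{\lambda_0}=0$.
\end{proof}

\section{Kernels of cobordism maps}\label{section: kernels}

\begin{defn}
A cobordism $W:X\to Y$ is {\em simple} if it is the trace of a framed link $L\subset X$, the belt circles of its handles are torsion in $Y$, and the components of $L$ span a direct summand of $\oH(X)$. We then call $L$ simple as well.
\end{defn}

Equivalently, $W$ is tight, consists of $2$-handles, and the torsion of $H_1(X)$ surjects onto that of $H_1(W)$. Composites of simple cobordisms are simple. This section is devoted to the following theorem.

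\begin{thm}\label{thm: kernels}
For every $(X,\fs)$ there is an $\A(X)$-module isomorphism $\Psi:\sF(X,\fs)\to\sG(X,\fs)$ such that
$$\Psi(\ker\sF(W,\ft))=\ker\sG(W,\ft)$$
for all simple cobordisms $(W,\ft)$ that start at $(X,\fs)$.
\end{thm}

\subsection{Surjectivity}

Let $W:X\to Y$ be the trace of $L$, and let $C$ consist of framed push-offs of components of $L$. In $Y$ these are $0$-framed meridians of the belt circles, so $i_C$ is injective on $\sH(Y)$. Since $\sH(W_C,\ft)i_C=i_C\sH(W,\ft)$, we have
\begin{equation}\label{eqn: easy}
\ker i_C\subset\ker\sH(W,\ft)\quad\text{for all }\ft.
\end{equation}

\begin{prop}\label{prop: onto}
Suppose that the belt circles of $W$ are torsion in $Y$. Fix $\ft_0$ and $z\in\sH(Y,\ft_0|_Y)$. If $C$ contains enough push-offs of each component of $L$, there is $y\in\sH(X_C)$ with
$$\sH(W_C,\ft_0)y=i_Cz,\qquad\sH(W_C,\ft)y=0\ \text{ for }\ft\neq\ft_0.$$
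\end{prop}

\begin{proof}
If one $C$ works, so does any larger one, by applying $i$ to $y$. Let $K_1,\dots,K_n\subset Y$ be the belt circles, with framings $\lambda_j$. Then $W$ is the reverse of their trace.

\step{Step 1.} If a knot has order $k$, a rational Seifert surface closes up in $d^\mu$ to a surface with square $k^2\mu$ and Euler characteristic $-k(k-1)\mu+O(1)$. By (P5), $d^\mu=0$ for $\mu\gg0$, and then $f^{\mu+1}$ is onto. Choose large framings $\mu_1,\dots,\mu_n$ on the $K_j$ in turn. The reversed trace $W^\mu$ then has surjective total map. So $z=\sum_\ft\sH(W^\mu,\ft)w$ for some $w$, where $\ft$ runs over a finite set of extensions of $\ft_0|_Y$.

\step{Step 2.} Suppose $U^Nw=0$. Let $O$ be a split unknot, and take
\begin{equation}\label{eqn: m}
\ell>4N,\qquad m=2N+\lceil(\ell+1)/2\rceil.
\end{equation}
By Lemma~\ref{lemma: large}(2) and (P4) for $O$, we have $i_mw=f_m^{-\ell}w'$ for some $w'$. The cobordism $f_m^{-\ell}$ contains a surface of genus $m$ and square $\ell$. By (P5), its component of index $c$ vanishes unless $|c|\leq4N$. These values of $c$ are distinct modulo $2\ell$, so they give distinct $\op{Spin}^c$ structures on the incoming end.

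Repeat this $n$ times, with unknots $O_1,\dots,O_n$ and numbers $N_j,\ell_j,m_j$. Each $\ell_j$ can be taken arbitrarily large once $N_j$ is known. Let $C$ be the union of the meridians used, and let $W_0$ be the reversed trace of the $K_j$ with framings $\mu_j$ and the $O_j$ with framings $-\ell_j$ in $Y_C$. Splitting the last element according to $\op{Spin}^c$ structures gives a finite sum
$$i_Cz=\sum_\tau\sH(W_0,\tau)y_\tau,\qquad\tau=(\ft,c_1,\dots,c_n),\quad|c_j|\leq4N_j.$$
Moreover, $y_\tau$ is killed by $\sH(W_0,\tau')$ whenever $\tau'$ differs from $\tau$ in some $c_j$.

\step{Step 3.} For each $j$, add $k_j=\lambda_j-\mu_j+\ell_j$ split unknots with framing $+1$. This blows up $W_0$. Slide $K_j$ over $O_j$ and over these unknots. The knots $K_j\#O_j$ now have the framings $\lambda_j$, and their reversed trace is $W_C$. Thus the blow-up of $W_0$ is $W_CV$ for some cobordism $V$.

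Extensions of $\ft_0|_Y$ over $W_C$ are determined by the values of $c_1$ on the rational classes of the $n$ handles, and each value ranges over a coset of $2\Z$. The contributions of $\ft$ and $c_j$ to the $j$th value are bounded independently of $\ell_j$, while $k_j$ grows with $\ell_j$. So for large $\ell_j$ we can extend each $\tau$, with $c_1=\pm1$ on the exceptional spheres, to a $\op{Spin}^c$ structure $\widetilde\tau$ that restricts to $\ft_0$ on $W_C$. Put
$$y=\sum_\tau\sH(V,\widetilde\tau)y_\tau.$$

A $\op{Spin}^c$ structure on $W_CV$ that agrees with $\widetilde\tau$ on $V$ has the form $\widetilde\tau+\sum a_jPD[\Delta_j]$, where $\Delta_j$ is the disk in the $j$th handle of $W_C$ bounded by $K_j\#O_j$. Adding this class changes $c_j$ by $\pm2a_j\ell_j$. By (P3), its map kills $y_\tau$ unless all $a_j$ vanish, in which case it sends $y_\tau$ to $\sH(W_0,\tau)y_\tau$. The proposition follows from (P2).
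\end{proof}

\subsection{Kernels of single handles}

Consider the following converse of \eqref{eqn: easy}:
\begin{itemize}
\item[$(*)$] If $K\subset B$ is torsion and $z\in\sH(X^\lambda)$ is killed by every $f^\lambda_\ft$, then $i_mz=0$ for some $m$.
\end{itemize}

\begin{lemma}\label{lemma: descent}
Let $K$ be torsion and $z\in\sH(X^\lambda)$. If $i_me^\lambda z=0$, then $i_{m'}z=0$ for some $m'\geq m$.
\end{lemma}

\begin{proof}
By (P4), $i_mz=d_m^\lambda w$ for some $w\in\sH(B_m)$. By Proposition~\ref{prop: onto}, the image $w'$ of $w$ in $\sH(B_{m'})$ lies in the image of $f_{m'}^{\lambda+1}$ for large $m'$. Hence $i_{m'}z=d^\lambda_{m'}w'=0$.
\end{proof}

\begin{lemma}\label{lemma: star F}
Statement $(*)$ holds for $\sF$.
\end{lemma}

\begin{proof}
Suppose $U^Nz=0$, and take $m$ from Lemma~\ref{lemma: large}(1). By (P3), the element $z'=e^{\lambda+k-1}\cdots e^\lambda z$ is killed by every component of $f^{\lambda+k}$. It is also killed by $U^N$. So $i_mz'=0$ for $k\gg0$. Apply Lemma~\ref{lemma: descent} $k$ times.
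\end{proof}

\subsection{Proof of Theorem~\ref{thm: kernels}}

The theorem follows from the next two lemmas.

\begin{lemma}\label{lemma: inclusion}
There is an $\A(X)$-module isomorphism $\Psi:\sF(X,\fs)\to\sG(X,\fs)$, graded if $\fs$ is torsion, such that $\Psi(\ker\sF(W,\ft))\subset\ker\sG(W,\ft)$ for all simple $(W,\ft)$. If $(*)$ holds for $\sG$, we can arrange equality.
\end{lemma}

\begin{proof}
By (P1) the set of module isomorphisms is profinite, and our conditions are closed. So it suffices to treat finitely many cobordisms $(W_j,\ft_j)$, and only elements killed by a fixed $U^N$. We may assume that the attaching links are disjoint. In Steps 1 and 2 we assume that $(*)$ holds for $\sH$.

\step{Step 1.} Let $W:X\to Y$ consist of $2$-handles whose belt circles are torsion in $Y$. We claim that there is a link $C$ satisfying \eqref{eqn: easy} in both theories, such that $i_C$ kills each element of $\sH(X)[N]$ that is killed by all $\sH(W,\ft)$.

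The rational linking form of the belt circles has an orthogonal basis. Slide the handles to an integral basis that spans the same flag. Then each belt circle is torsion in the outgoing end of its own handle, so $(*)$ applies to each handle and the sums in (P2) have one term.

Write $W=W''W'$, where $W'$ is the first handle. Suppose that all $\sH(W,\ft)$ kill $z$. Then all components of $W''$ kill the finitely many nonzero elements $\sH(W',\ft')z$. By induction, $i_{C''}$ kills them too, where $C''$ consists of enough push-offs of the later attaching circles. So all components of $W'_{C''}$ kill $i_{C''}z$, and $(*)$ finishes the induction.

\step{Step 2.} Slide the handles of $W_j$ so that some attaching circles form part of a basis of $\oH(X)$ and the others are torsion. Then $\ker(H^2(W_j)\to H^2(X))$ is freely generated by the duals of the cocores of the latter.

Apply Lemma~\ref{lemma: ribbon} to all these torsion circles, for all $j$, with one large $P$. We obtain a cobordism $r:X\to X'$ and decompositions
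$$W_j'\,r=r_j\,W_j.$$
Here $W'_j$ consists of $2$-handles with torsion belt circles, and $r_j$ is the union of the cobordisms of Lemma~\ref{lemma: ribbon} for the other links. Glue the $\ft_j$ along $X$. This gives $\op{Spin}^c$ structures on all these cobordisms, with the one on $r$ independent of $j$. The maps of $r$ and $r_j$ are isomorphisms.

Changing the $\op{Spin}^c$ structure on $W'_j$, while keeping it fixed on $X'$, changes $\ft_j$ by $P$ times an element of $\ker(H^2(W_j)\to H^2(X))$. This group is torsion-free, and only finitely many maps $\sH(W_j,\ft)$ are nonzero on $\sH(X)[N]$. So, for $P$ large and $z\in\sH(X,\fs)[N]$, we have $\sH(W_j,\ft_j)z=0$ if and only if all components of $W_j'$ kill $\sH(r)z$.

By Step 1 there are links $C_j\subset X'$, which we may take disjoint, such that on $\sH(X,\fs)[N]$
$$\ker\big(i_{C_j}\sH(r)\big)=\ker\sH(W_j,\ft_j).$$
The inclusion $\subset$ uses only \eqref{eqn: easy}, so it holds in both theories without $(*)$.

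\step{Step 3.} Apply Proposition~\ref{prop: KS} to the $C_j$, and transport the isomorphism from $X'$ to $X$ by the maps of $r$. Since $(*)$ holds for $\sF$, this proves the lemma.
\end{proof}

\begin{lemma}\label{lemma: star G}
Statement $(*)$ holds for $\sG$.
\end{lemma}

\begin{proof}
By (P3) and Lemma~\ref{lemma: descent}, we may assume that $\lambda>0$. Then the two ends of each $(f^\lambda,\ft)$ are both torsion or both non-torsion. We treat the torsion case; in the other case all modules are finite and one ignores the degrees.

We may assume that $z\in\sG(X^\lambda,\fs)[N]$ is homogeneous. Let $\mathcal T$ be the finite set of $\ft$ for which $f_\ft^\lambda$ is nonzero on $\sF(X^\lambda,\fs)[N]$. Choose $m$ so large that:
\begin{itemize}
\item $(*)$ holds with this $m$ for all elements of $\sF(X^\lambda,\fs)[N]$;
\item Proposition~\ref{prop: onto} holds, in both theories, for each $\ft\in\mathcal T$ and each element of $\sH(B,\ft|_B)$ of degree $\deg z+\deg f_\ft^\lambda$.
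\end{itemize}
Write $h_\ft$ for the components of $f_m^\lambda$. Let $p^1,\dots,p^m$ and $\sigma^1,\dots,\sigma^m$ be the maps $p$ and $\sigma$ of the individual meridians. Put
$$I_\sH=\bigcap_j\ker p^j\subset\sH(X^\lambda_m,\fs).$$
This submodule contains the image of $i_m$, and the corresponding intersection in $\sH(B_m)$ is $i_m\sH(B)$. The projection $\prod_j(1-\sigma^jp^j)$ commutes with $h_\ft$. So, in the degree of $i_mz$, the map $h_\ft$ sends $I_\sH$ onto the corresponding graded piece of $i_m\sH(B,\ft|_B)$ for $\ft\in\mathcal T$.

Take $\Psi$ from Lemma~\ref{lemma: inclusion} for $X_m^\lambda$. The cobordisms $p^j$ and $f_m^\lambda$ are simple. Each $p^j$ is onto in both theories, so by (P7) its two kernels have the same dimension in each degree. Hence $\Psi(I_\sF)=I_\sG$. The same dimension count shows that $\Psi$ maps $I_\sF\cap\ker h_\ft$ onto $I_\sG\cap\ker h_\ft$ in the degree of $i_mz$.

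Now $i_mz\in I_\sG\cap\ker h_\ft$, and by Lemma~\ref{lemma: identities}
$$\Psi^{-1}i_mz=\omega_m\Psi^{-1}\sigma_mz=i_mz',\qquad z'=p_m\Psi^{-1}\sigma_mz\in\sF(X^\lambda,\fs)[N].$$
So $h_\ft i_mz'=0$, and hence $f_\ft^\lambda z'=0$, for $\ft\in\mathcal T$. For the other $\ft$ this holds by the definition of $\mathcal T$. Thus $i_mz'=0$, and $i_mz=0$.
\end{proof}

\section{The isomorphisms $\Psi_L$}\label{section: Psi}

Here we attach an isomorphism to each simple link in a fixed manifold, and prove Theorem~\ref{thm: tight}.

\subsection{Construction}

\begin{thm}\label{thm: links}
Fix $(Z,\fs)$. To each simple link $L\subset Z$ with surgery $Y$, and each extension $\ft$ of $\fs$ over its trace, one can assign an $\A(Y)$-module isomorphism $\Psi_L:\sF(Y,\ft|_Y)\to\sG(Y,\ft|_Y)$ such that:
\begin{enumerate}
\item $\Psi_L$ is unchanged by isotopies, by handle slides, and by adding a split $(-1)$-framed unknot with $c_1=\pm1$;
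\item if $L\subset L'$ are simple, with compatible $\op{Spin}^c$ structures, and $V$ is the trace of $L'-L$, then $\sG(V)\Psi_L=\Psi_{L'}\sF(V)$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose a countable family $\mathcal L$ of pairwise disjoint framed knots that is $C^\infty$-dense among framed knots in $Z$. For a finite sublink $C\subset\mathcal L$, define $Z_C$ using thin tubular neighborhoods; the choice is contractible. Let $\mathcal I_C$ be the set of isomorphisms for $(Z_C,\fs)$ that satisfy Theorem~\ref{thm: kernels}. It is compact and nonempty.

If $C\subset C'$, the cobordism $p:Z_{C'}\to Z_C$ is simple and its map is onto. So each element of $\mathcal I_{C'}$ descends to an element of $\mathcal I_C$. By compactness there is a family $\Psi^C\in\mathcal I_C$ that commutes with all the maps $p$. It also commutes with the maps $i$, because $ip=\omega$ and $p$ is onto.

Let $W:Z\to Y$ be the trace of $L$. Call $C\subset\mathcal L$ {\em $L$-trivial} if it is disjoint from $L$ and is a $0$-framed unlink in $Y$. Then $W_C$ is simple, so $\Psi^C$ induces an isomorphism
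$$\op{im}\sF(W_C,\ft)\to\op{im}\sG(W_C,\ft).$$
It is $\A(Y_C)$-linear, since $W_C$ is tight. Restrict it to the elements killed by all the $\gamma$. By Lemma~\ref{lemma: identities}, we obtain an isomorphism $\psi_C$ from a submodule of $\sF(Y)$ to a submodule of $\sG(Y)$. It is characterized by
$$\sF(W_C,\ft)y=i_Cz\quad\Longrightarrow\quad\sG(W_C,\ft)\Psi^Cy=i_C\psi_C(z).$$
If $C\subset C'$ are both $L$-trivial, then $\psi_{C'}$ extends $\psi_C$, since $i$ commutes with all the maps involved.

Push-offs of $L$ can be approximated by sublinks of $\mathcal L$. By Proposition~\ref{prop: onto}, any element of $\sF(Y,\ft|_Y)$ lies in the domain, and any element of $\sG(Y,\ft|_Y)$ in the range, of $\psi_{C''}$ for such a link $C''$.

Given $L$-trivial links $C$ and $C'$, we can take $C''$ to consist of meridians of the belt circles so small that their disks miss chosen spanning disks of $C$ and of $C'$. Then $C\cup C''$ and $C'\cup C''$ are $L$-trivial. Hence $\psi_C$ and $\psi_{C'}$ agree wherever both are defined. The maps $\psi_C$ therefore fit together to an isomorphism $\Psi_L$.

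(1) A link $C$ that computes $\Psi_L(z)$ still does so after a small isotopy of $L$. So $\Psi_L(z)$ is locally constant along any isotopy. A handle slide can be made in the complement of $C$, and then it does not change $W_C$. The blow-up is covered by (P3).

(2) Compute $\Psi_L(z)$ with push-offs $C$ close to $L$. They are also $L'$-trivial, and $\sH(V_C)i_C=i_C\sH(V)$. Apply $\sH(V_C)$ to both sides of the implication above.
\end{proof}

\subsection{Removing $1$- and $3$-handles}

\begin{lemma}\label{lemma: handles}
Every tight $\op{Spin}^c$ cobordism $V:X\to Y$ factors as $X\stackrel{V_1}\longrightarrow M\stackrel{V_2}\longrightarrow Y$, where $V_1$ is a tight rational homology cobordism made of $1$- and $2$-handles, so that the following holds. There are simple $\op{Spin}^c$ cobordisms $q:\widetilde M\to M$ and $j:M\to M'$ with $b^+=0$ such that $V_2q$ and $jV_1$ are simple, and $\sH(q)$ and $\sH(j)$ are isomorphisms in both theories.
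\end{lemma}

\begin{proof}
Decompose $V$ into $1$-, $2$- and $3$-handles. By tightness, for each $1$-handle there is a loop $\gamma_i$ that runs once over it, misses the other $1$-handles, and is torsion in $V$. After adding cancelling pairs, we may assume that the $\gamma_1,\dots,\gamma_k$ generate the torsion of $H_1(V)$.

Slide the $2$-handles so that the first $k$ attaching circles have the same rational span as the $\gamma_i$. Let $V_1$ consist of the $1$-handles and these $2$-handles. The $\gamma_i$ are torsion in $M$. Let $j$ be their trace, with very negative framings chosen in turn. Its handles cancel the $1$-handles, so $jV_1$ is simple.

The cobordism $V_2$ is tight. The kernel of $H_1(V_2)\to H_1(V)$ is generated by the belt circles of $V_1$, which are torsion in $M$. So the torsion of $H_1(M)$ surjects onto that of $H_1(V_2)$.

Turn $V_2$ upside down, so that it consists of $1$- and $2$-handles attached to $Y$. For each $1$-handle choose a loop $\delta_i$ that runs once over it and misses the others. By tightness we can take $\delta_i$ to be torsion in $V_2$. The kernel of $H_1(M)\to H_1(V_2)$ is generated by meridians of the attaching circles. After band sums with these meridians, $\delta_i$ is torsion in $M$. Let $q$ be the reversed trace of the $\delta_i$, with very positive framings chosen in turn. Its handles cancel the $3$-handles of $V_2$, so $V_2q$ is simple.

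By (K1) there are $\op{Spin}^c$ structures for which $\sF(q)$ and $\sF(j)$ are isomorphisms. By Theorem~\ref{thm: links}(2) with $L$ empty, so are $\sG(q)$ and $\sG(j)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: tight}}

Apply Lemma~\ref{lemma: handles} to the given cobordism $V:X\to Y$. Draw the $1$-handles of $V_1$ as dotted circles with meridians $\gamma_i$, and replace them by $0$-framed unknots. This is surgery on $k$ loops. It produces a simple cobordism $w:X\to M$, to which we extend the $\op{Spin}^c$ structure from the complement of the loops.

The slides that cancel the $1$-handles in $jV_1$, followed by slides over the $0$-framed unknots, turn the link of $jw$ into the link of $jV_1$ together with a split union $\Pi$ of Hopf links.

Push the $\delta_i$ through $w$ into $X$, where they are torsion, and let $Z$ be surgery on them. This gives cobordisms $q':Z\to X$ and $w':Z\to\widetilde M$ with $wq'=qw'$. They are simple when the framings are large. Apply Theorem~\ref{thm: links} to $Z$, naming links by their traces, and put
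$$\Psi_X=\Psi_{\Pi q'},\qquad\Psi_M=\Psi_{wq'}=\Psi_{qw'},\qquad\Psi_Y=\Psi_{V_2qw'}.$$
Then
\begin{gather*}
\sG(j)\Psi_M\sF(V_1)=\Psi_{jwq'}\sF(jV_1)=\sG(j)\sG(V_1)\Psi_X,\\
\sG(V_2)\Psi_M\sF(q)=\sG(V_2q)\Psi_{w'}=\Psi_Y\sF(V_2)\sF(q).
\end{gather*}
Cancelling $\sG(j)$ and $\sF(q)$ gives $\sG(V)\Psi_X=\Psi_Y\sF(V)$.\qed

\section{Proof of Theorem~\ref{thm: natural}}\label{section: natural}

We apply Theorem~\ref{thm: links} to $Z=\#2(S^1\times S^2)$, with the $\op{Spin}^c$ structure whose $c_1$ is $2$ on the first sphere $S$ and $0$ on the second. Regard $Z$ as $0$-surgery on an unlink. Let $L_0$ consist of the two meridians with framing $-1$, so that surgery on $L_0$ is $S^3$.

A {\em presentation} of a $\op{Spin}^c$ rational homology sphere $Y$ is a framed link $L\subset S^3$, a $\op{Spin}^c$ structure on its trace, and an identification of the surgery with $Y$. The link $L_0\cup L$ is simple. Add split $0$-framed Hopf links to $L$, with $c_1=0$, until its trace has $b^+=n$. Let $\Psi_Y^{(n)}$ be the resulting isomorphism.

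\subsection{Independence of the presentation}

\begin{lemma}\label{lemma: kirby}
Any two presentations of $Y$ give the same $\Psi^{(n)}_Y$ for all large $n$.
\end{lemma}

\begin{proof}
By Kirby's theorem \cite[Theorem~5.3.6]{GS}, after adding split $(\pm1)$-framed unknots the two links are related by slides and isotopies that induce the given identification. With extra $(-1)$-framed unknots present, each $(+1)$-framed unknot can be traded for a Hopf link. Isotopies in $S^3$ are realized in $Z$ by isotopies and slides over $L_0$.

By Theorem~\ref{thm: links}(1), it therefore suffices to compare two $\op{Spin}^c$ structures on one trace $W:Z\to Y$ that agree on the boundary, after adding a further Hopf link $x\cup y$. Since $W$ is simply connected, they are determined by their Chern classes $c$ and $c+2PD[\xi]$, where $\xi\in H_2(W)$. We may assume that $\xi^2$ is even. Otherwise blow up and add the exceptional class to $\xi$, with the sign that changes the value of $c_1$ on it from $1$ to $-1$.

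Let $\eta\in H_2(W)$ have even square. Move the circle $x$ by a homotopy in $W$ that sweeps out $\eta$ and returns to its start, dragging its meridian $y$ along. As $W$ consists of $2$-handles, the homotopy is a sequence of isotopies in $Z$, slides of $x$, and crossing changes that involve $x$. The crossing changes are realized by slides over $y$, and so are changes of the framing of $x$ by even integers.

We obtain slides and isotopies from the link to itself. They induce the identity on $Y$ up to isotopy, because the surgeries on $x$ and $y$ cancel at every stage. On homology they induce the isometry
$$E(y,\eta):\quad y\mapsto y,\qquad x\mapsto x+\eta-\tfrac12\eta^2y,\qquad a\mapsto a-(a\cdot\eta)y\quad(a\in H_2(W)).$$
Exchanging $x$ and $y$ gives $E(x,\eta)$. By Theorem~\ref{thm: links}(1), composing $c$ with these isometries does not change the isomorphism.

Initially $c(x)=c(y)=0$. The class $S$ pairs trivially with $H_2(W)$, and $c(S)=2$. We make four moves:
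\begin{itemize}
\item $E(x,S)$ makes $c(y)=2$;
\item $E(y,-\xi)$ adds $2PD[\xi]$ to $c$ on $H_2(W)$, and changes $c(x)$ by an even integer;
\item $E(y,kS)$, for a suitable $k$, restores $c(x)=0$;
\item $E(x,-S)$ restores $c(y)=0$.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lemma: shift}
If $V:X\to Y$ is a $\op{Spin}^c$ cobordism between rational homology spheres with $b_1(V)=0$, then for all large $n$
$$\sG(V)\Psi_X^{(n)}=\Psi_Y^{(n+b^+(V))}\sF(V).$$
\end{lemma}

\begin{proof}
If $V$ is simple, add its link to a presentation of $X$, and use Theorem~\ref{thm: links}(2) and Lemma~\ref{lemma: kirby}. In general $V$ is tight. With the notation of Lemma~\ref{lemma: handles}, the formula holds for $j$, $jV_1$, $q$ and $V_2q$. Cancelling the maps of $j$ and $q$ gives it for $V_1$ and $V_2$.
\end{proof}

\subsection{Independence of $n$}

\begin{lemma}\label{lemma: stable}
For each $z\in\sF(Y,\fs)$, the sequence $\Psi_Y^{(n)}(z)$ is eventually constant.
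\end{lemma}

\begin{proof}
We cover $z$ by a cobordism with $b^+=1$, and show that this cobordism satisfies the formula of Lemma~\ref{lemma: shift} with no shift as well.

\step{Step 1.} Suppose $U^Nz=0$, and take $\ell,m$ as in \eqref{eqn: m}. Let $T$ be the sum of $m$ left-handed trefoils, $\Lambda=S^3_{-\ell}(T)$ and $X=Y\#\Lambda$. Let $b:X\to Y$ be the reversed trace. By Lemma~\ref{lemma: large}(3) and (P4), $z$ lies in the image of the total map of $b$. By (P5), only components with $|c|\leq4N$ are nonzero. So we may assume that $z=\sF(b,c)y$ for one such $c$.

From now on $X^\lambda$, $d^\lambda$ and $e^\lambda$ refer to the mirror $\overline T$, placed in a ball of $X$. The cobordism $b$ contains the $\ell$-trace of $\overline T$. So $b=b'd^\ell$, where
$$b':X^\ell=Y\#\Lambda\#-\Lambda\to Y$$
has $b_1=b^+=0$. By Lemma~\ref{lemma: shift} for $b'$ and for $d^\ell$, it suffices to prove that for large $n$
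\begin{equation}\label{eqn: no shift}
d_c^\ell\,\Psi_X^{(n)}y=\Psi_{X^\ell}^{(n)}d_c^\ell\,y.
\end{equation}

Let $e:X^0\to X^\ell$ be the trace of $\ell$ meridians with framing $-1$. Then $ed^0$ is a blow-up of $d^\ell$. Since $|c|\leq\ell$, we can choose $c_1=\pm1$ on the exceptional spheres so that $c_1=0$ on the $0$-trace. The other terms of the sum (P2) are multiples of $d^\ell_{c+2k\ell}$ with $k\neq0$, and these vanish by (P5). Thus, in both theories,
\begin{equation}\label{eqn: factor}
d_c^\ell=\sH(e)\,d_0^0.
\end{equation}

\step{Step 2.} The knot $\overline T$ is obtained from the unknot by $(+1)$-surgery on $m$ crossing circles. Take the first component of $L_0$, a presentation of $X$ with $b^+=n-m$, and these $m$ circles in the second summand of $Z$. This is a simple link whose surgery is $X^0$. Let $\Psi_0$ be its isomorphism.

Attaching the handles of $e$ completes this link to a presentation of $X^\ell$ with $b^+=n$, the first meridian being the second component of $L_0$. So, for large $n$,
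\begin{equation}\label{eqn: e}
\sG(e)\Psi_0=\Psi^{(n)}_{X^\ell}\sF(e).
\end{equation}

Let $g:X^0\to X\#S^1\times S^2$ consist of $m$ handles with framing $-1$ and $c_1=1$ that undo the crossing changes. Adding them to the link gives an isomorphism $\Psi_0'$ for $X\#S^1\times S^2$, with $\sG(g)\Psi_0=\Psi_0'\sF(g)$. By (P3), $\sH(g)d_0^0$ is the injective map $i$ of a $0$-framed unknot.

Adding also the second component of $L_0$, with trace $p$, gives a presentation of $X$ with $b^+=n$. So $\sG(p)\Psi_0'=\Psi_X^{(n)}\sF(p)$ for large $n$. By Lemma~\ref{lemma: formal}(1), $\sH(p)$ is onto and $i\,\sH(p)=\gamma$. It follows that
\begin{equation}\label{eqn: i}
\Psi_0'\,i=i\,\Psi_X^{(n)}.
\end{equation}

\step{Step 3.} For $\lambda\geq2m$, every component of $e^{\lambda-1}\cdots e^0$ kills $d_0^0y$, by (P3) and (P5). By Theorem~\ref{thm: links}(2), the same is true of $\Psi_0d_0^0y$. Lemma~\ref{lemma: image} then gives $\Psi_0d_0^0y=d_0^0y'$ for some $y'\in\sG(X)$.

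Apply $\sG(g)$ and use \eqref{eqn: i}. We get $iy'=i\Psi_X^{(n)}y$, so $y'=\Psi_X^{(n)}y$. Now apply $\sG(e)$ instead. By \eqref{eqn: factor} and \eqref{eqn: e}, we obtain \eqref{eqn: no shift}.
\end{proof}

\subsection{Completion of the proof}

Define $\Psi_{Y,\fs}(z)=\lim_n\Psi_Y^{(n)}(z)$. On each finite submodule $\sF(Y,\fs)[N]$ this agrees with $\Psi_Y^{(n)}$ for large $n$, so it is an isomorphism of $\F[U]$-modules. Lemma~\ref{lemma: shift} shows that Diagram~\eqref{eqn: square} commutes.\qed

\section{Proof of Theorem~\ref{thm: closed}}\label{section: closed}

\subsection{The closed invariants}

We recall the following from \cite{OS2} and \cite[\S\S3,~27]{KM}. Each theory has a $U$-completed minus version $\sH^-$, and $\sH^-(Y,\fs)$ is dual to $\sH(-Y,\fs)$, compatibly with module structures and cobordism maps. There is a connecting map $\delta:\sH\to\sH^-$ that commutes with cobordism maps and with the $\A$-action. It is an isomorphism for non-torsion $\fs$.

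Write $I^\sH_\ft:\A(\mathcal X)\to\F$ for the closed invariant. Cut $\mathcal X=\mathcal X_1\cup\mathcal X_2$ along a $3$-manifold $M$ such that $b^+(\mathcal X_i)>0$ and $H^1(M)\to H^2(\mathcal X)$ is zero. For $a\in\A(\mathcal X_1)$, choose $y\in\sH(M)$ such that $\delta y$ is the relative invariant of $\mathcal X_1$ with $a$ inserted. Then $I_\ft^\sH(a)$ is the coefficient of the lowest generator in the image of $y$ in $\sH(S^3)$ under the punctured $\mathcal X_2$.

In both theories, $I^\sH_\ft$ is supported in the same single degree, the expected dimension. It vanishes for all but finitely many $\ft$, and it is unchanged by a blow-up with $c_1=\pm1$.

\subsection{A cyclic module}

\begin{lemma}\label{lemma: cyclic}
Let $\Sigma$ be a closed surface of genus $g$, and give $\Sigma\times D^2$ a $\op{Spin}^c$ structure with $c_1\neq0$. Let $\fs$ be its restriction to the boundary. Then the relative invariant of $\Sigma\times D^2$ generates $\sH^-(\Sigma\times S^1,\fs)$ over $\A(\Sigma\times S^1)$.
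\end{lemma}

\begin{proof}
The manifold $\Sigma\times S^1$ is $0$-surgery $X^0$ on the Borromean knot in $B=\#2g(S^1\times S^2)$. Punctured and turned around, $\Sigma\times D^2$ is $f^0$ followed by $3$-handles. By duality and Lemma~\ref{lemma: formal}(1), it suffices to show that $f^0$ is injective on $\sH(X^0,\fs)$. Only one component of $f^0$ is involved, and $f^0$ is simple. So by Theorem~\ref{thm: kernels} we may assume that $\sH=\sF$.

Suppose $f^0y=0$. By (P3), every component of $f^\lambda$ kills $e^{\lambda-1}\cdots e^0y$. The complex of the Borromean knot has zero differential \cite[\S9]{OS3}. So, by \eqref{eqn: E} and (K1), these components are jointly injective for $\lambda\gg0$. By Lemma~\ref{lemma: image}, $y$ lies in the sum of the images of the maps $d_\ft^0$ with target $\sF(X^0,\fs)$. These images are zero, because $U$ is onto on $\sF(B)$ and nilpotent on the target.
\end{proof}

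\subsection{Completion of the proof}

Choose orthogonal classes $\alpha,\beta\in H_2(\mathcal X)$ of positive square. Blow up $\alpha^2$ times, and put $\alpha'=\alpha-\sum E_i$. Then $(\alpha')^2=0$, and we can choose $c_1=\pm1$ on the $E_i$ so that $\langle c_1(\ft),\alpha'\rangle\neq0$.

Represent a large multiple of $\alpha'$ by a connected surface $\Sigma$. Then $I^\sH_{\ft+kPD[\Sigma]}=0$ for all $k\neq0$, in both theories. Add tubes to $\Sigma$ so that $H_1(\Sigma)\to H_1(\mathcal X)$ is onto. Represent $\beta$ by a surface disjoint from $\Sigma$, and let $\mathcal X_2$ be its neighborhood. This is a cut of the kind described above.

Let $\nu=\Sigma\times D^2$ be a neighborhood of $\Sigma$, and put $Y_0=\partial\nu$ and $\A=\A(Y_0)$. Let $\zeta\in\sH(Y_0,\ft|_{Y_0})$ be the preimage under $\delta$ of the relative invariant of $\nu$. It generates this module by Lemma~\ref{lemma: cyclic}.

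Let $\widehat W:Y_0\to S^3$ be the punctured complement of $\nu$. The $\op{Spin}^c$ structures that agree with $\ft$ on $\nu$ and on $\widehat W$ are the $\ft+kPD[\Sigma]$, because the other classes of $H_2(Y_0)$ die in $\nu$. Since $\delta$ commutes with the map of $\mathcal X_1-\nu$, the composition law gives
\begin{equation}\label{eqn: closed}
I^\sH_\ft(a)=\text{the lowest coefficient of }\sH(\widehat W,\ft)(a\zeta),\qquad a\in\A.
\end{equation}

Let $W$ be the complement of $\nu$ and of a neighborhood of a wedge of circles that represent a basis of $\oH(\mathcal X)$. It is a cobordism from $Y_0$ to $\#b_1(\mathcal X)(S^1\times S^2)$. The meridian of $\Sigma$ is torsion in $W$, so $\oH(W)=\oH(\mathcal X)$ and $W$ is tight.

The cobordism $\widehat W$ is $W$ followed by $3$-handles. By Lemma~\ref{lemma: formal}(1) and \eqref{eqn: closed}, $\sH(W,\ft)(a\zeta)=0$ if and only if $I^\sH_\ft(aa')=0$ for all $a'\in\A$. As $\zeta$ is a generator and $\A$ is commutative, the ideal
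$$\{a\in\A\ |\ I_\ft^\sH(aa')=0\text{ for all }a'\in\A\}$$
is the annihilator of the module $\sH(Y_0,\ft|_{Y_0})/\ker\sH(W,\ft)$. By Theorem~\ref{thm: tight}, this ideal is the same in the two theories.

In the degree where $I_\ft^\sH$ is supported, the ideal is the kernel of $I_\ft^\sH$. A linear functional over $\F$ is determined by its kernel, and $\A\to\A(\mathcal X)$ is onto. Hence $I^\sF_\ft=I^\sG_\ft$.\qed

\begin{thebibliography}{DLVW}

\bibitem[Be]{Be} G.~Beiner, {\em Infinite ECH capacities and Anosov flows}, arXiv:2606.28316.

\bibitem[CGH]{CGH} V.~Colin, P.~Ghiggini and K.~Honda, {\em The equivalence of Heegaard Floer homology and embedded contact homology III: from hat to plus}, arXiv:1208.1526.

\bibitem[CG]{CG} D.~Cristofaro-Gardiner, {\em The absolute gradings on embedded contact homology and Seiberg--Witten Floer cohomology}, Algebr. Geom. Topol. 13 (2013).

\bibitem[DLVW]{DLVW} A.~Daemi, T.~Lidman, D.~S.~Vela-Vick and C.-M.~M.~Wong, {\em Ribbon homology cobordisms}, Adv. Math. 408 (2022).

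\bibitem[EHL]{EHL} S.~Eli, J.~Hom and T.~Lidman, {\em Distinguishing exotic $\mathbb R^4$'s with Heegaard Floer homology}, arXiv:2601.08767.

\bibitem[FR]{FR} R.~Fenn and C.~Rourke, {\em On Kirby's calculus of links}, Topology 18 (1979).

\bibitem[GS]{GS} R.~Gompf and A.~Stipsicz, {\em $4$-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

\bibitem[HR]{HR} Y.~Huang and V.~G.~B.~Ramos, {\em An absolute grading on Heegaard Floer homology by homotopy classes of oriented $2$-plane fields}, J. Symplectic Geom. 15 (2017).

\bibitem[HT]{HT} M.~Hutchings and C.~H.~Taubes, {\em Proof of the Arnold chord conjecture in three dimensions, II}, Geom. Topol. 17 (2013).

\bibitem[Ii]{Ii} N.~Iida, {\em The three-dimensional symplectization question for small Seifert L-spaces and further classes}, arXiv:2609.29534.

\bibitem[JM]{JM} S.~Jabuka and T.~Mark, {\em Product formulae for Ozsv\'ath--Szab\'o four-manifold invariants}, Geom. Topol. 12 (2008).

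\bibitem[JTZ]{JTZ} A.~Juh\'asz, D.~Thurston and I.~Zemke, {\em Naturality and mapping class groups in Heegaard Floer homology}, Mem. Amer. Math. Soc. 273 (2021).

\bibitem[KM]{KM} P.~Kronheimer and T.~Mrowka, {\em Monopoles and three-manifolds}, Cambridge Univ. Press, 2007.

\bibitem[KMOS]{KMOS} P.~Kronheimer, T.~Mrowka, P.~Ozsv\'ath and Z.~Szab\'o, {\em Monopoles and lens space surgeries}, Ann. of Math. 165 (2007).

\bibitem[KLT]{KLT} \c{C}.~Kutluhan, Y.-J.~Lee and C.~H.~Taubes, {\em HF=HM, I--V}, Geom. Topol. 24 (2020).

\bibitem[OS1]{OS1} P.~Ozsv\'ath and Z.~Szab\'o, {\em Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. 159 (2004).

\bibitem[OS2]{OS2} P.~Ozsv\'ath and Z.~Szab\'o, {\em Holomorphic triangles and invariants for smooth four-manifolds}, Adv. Math. 202 (2006).

\bibitem[OS3]{OS3} P.~Ozsv\'ath and Z.~Szab\'o, {\em Holomorphic disks and knot invariants}, Adv. Math. 186 (2004).

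\bibitem[OS4]{OS4} P.~Ozsv\'ath and Z.~Szab\'o, {\em Knot Floer homology and rational surgeries}, Algebr. Geom. Topol. 11 (2011).

\bibitem[OS5]{OS5} P.~Ozsv\'ath and Z.~Szab\'o, {\em Holomorphic triangle invariants and the topology of symplectic four-manifolds}, Duke Math. J. 121 (2004).

\bibitem[Ra]{Ra} V.~G.~B.~Ramos, {\em Absolute gradings on ECH and Heegaard Floer homology}, Quantum Topol. 9 (2018).

\bibitem[Ta]{Ta} C.~H.~Taubes, {\em Embedded contact homology and Seiberg--Witten Floer cohomology I--V}, Geom. Topol. 14 (2010).

\bibitem[Wa]{Wa} C.~T.~C.~Wall, {\em Diffeomorphisms of $4$-manifolds}, J. London Math. Soc. 39 (1964).

\bibitem[Z1]{Z1} I.~Zemke, {\em Graph cobordisms and Heegaard Floer homology}, arXiv:1512.01184.

\bibitem[Z2]{Z2} I.~Zemke, {\em Link cobordisms and functoriality in link Floer homology}, J. Topol. 12 (2019).

\bibitem[Z3]{Z3} I.~Zemke, {\em Link cobordisms and absolute gradings on link Floer homology}, Quantum Topol. 10 (2019).

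\bibitem[Z4]{Z4} I.~Zemke, {\em Connected sums and involutive knot Floer homology}, Proc. Lond. Math. Soc. 119 (2019).

\bibitem[Z5]{Z5} I.~Zemke, {\em Knot Floer homology obstructs ribbon concordance}, Ann. of Math. 190 (2019).

\end{thebibliography}

\end{document}
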